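# One-phase free boundaries in the plane without topological assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jerison and Kamburov classified the blow-up limits of classical solutions of the planar one-phase problem whose free boundary contains no closed curve. We remove this assumption, using Bi's recent theorem on minimal surfaces of density two. We then prove a local rigidity theorem. A stationary solution close to a wedge $s|y|$, with $s\neq0,1$, is either the modulus of a harmonic function or a classical solution with a single chain of holes of comparable size. In particular, such wedge singularities form analytic curves. Finally, we determine exactly how the spacing of the holes varies along a chain.

## 1. Introduction

Write $z=x+iy$. A *classical solution* is a continuous function $u\ge0$ with the following properties. The free boundary $F(u)=\partial\{u>0\}$ is smooth, with $u>0$ on one side and $u=0$ on the other. The function $u$ is smooth up to $F(u)$ from the positive side, and
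$$\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }F(u).$$
Components of $\{u=0\}$ are called *holes*. The curvature $\kappa$ of $F(u)$ is taken positive on strictly convex holes. We say that classical solutions converge *smoothly* if they converge locally uniformly and their free boundaries converge in $C^\infty_{\rm loc}$ with multiplicity one.

Up to rigid motions and dilations $\rho u(z/\rho)$, the known entire classical solutions with nonempty free boundary are:

1. the half-plane solution $y^+$;
2. the two-plane solution $y^++(y+1)^-$;
3. the disk solution $\log^+|z|$;
4. the double hairpin [HHP], with positive phase $\{|x|<\pi/2+\cosh y\}$;
5. the Scherk solutions $S_s$, $0<s<1$ [BSS, Tr, JK2].

The solution $S_s$ is $2\pi$-periodic in $x$ and blows down to $s|y|$. Its holes are the translates by $2\pi\mathbb Z$ of
$$\Big\{|x|<\tfrac\pi2(1+s^2):\ (1-s^2)\cosh\tfrac{y}{1-s^2}\le(1+s^2)\cos\tfrac{x}{1+s^2}\Big\}.\tag{1.1}$$
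We call a rigid motion of $s|y|$ a *wedge of slope $s$*.

### Previous results

Jerison and Kamburov [JK1, Theorem 1.1] considered classical solutions on expanding disks whose free boundaries contain no closed curve. They proved that every limit is of type 1, 2 or 4, or is a wedge of slope $1$. They deduced that the free boundary is modelled on the hairpin near points of large curvature. They raised the multiply connected case in [JK2].

Traizet [Tr] classified the entire classical solutions of finite connectivity, and the periodic ones with finite connectivity in the quotient. See also [KLT] for the simply connected case and [BK1] for finite Morse index. Whether the list 1–5 is complete is recorded as open in [BK2].

Without topological assumptions, the best result on limits is due to Kriventsov and Weiss [KW], following [W2]. Limits are *variational solutions* $(u,\chi)$, defined in §2, and their free boundaries are rectifiable with locally finite length.

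Very recently Bi proved Meeks' Scherk uniqueness conjecture.

**Theorem** (Bi [Bi, Theorem 1.1]). *A connected, properly embedded minimal surface $M\subset\mathbb R^3$ without boundary, with $\operatorname{Area}(M\cap B_R)/\pi R^2\to2$ as $R\to\infty$, is a catenoid or a singly periodic Scherk surface.*

### New results

**Theorem 1.** *Let $u_k$ be classical solutions in $B_{R_k}$, with $R_k\to\infty$ and $0\in F(u_k)$. Then a subsequence converges either smoothly to a solution of type 1–5, or locally uniformly to a wedge of slope $s\in[0,1]$. All these limits occur.*

*Moreover, every globally Lipschitz variational solution on $\mathbb R^2$ is a constant, a wedge, or of type 1–5. In particular, the list 1–5 of entire classical solutions is complete.*

**Corollary 2.** *For every $\eta>0$ there is $K$ with the following property. Let $u$ be a classical solution in $B_1$, and let $p\in F(u)\cap B_{1/2}$ satisfy $|\kappa(p)|\ge K$. Then there is $q\in F(u)$ with $|q-p|\le K/(4|\kappa(p)|)$ and $\kappa(q)\ge|\kappa(p)|$ such that $\kappa(q)u(q+z/\kappa(q))$ is $\eta$-close in $B_{1/\eta}$ to a solution of type 3, 4 or 5. Closeness is uniform for the functions and in $C^2$ for the free boundaries.*

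The next theorem describes solutions near the new wedges on a disk of fixed size. It does for chains of holes what [JK1, Theorems 1.2–1.3] do for a single neck.

**Theorem 3.** *Let $s>0$, $s\ne1$ and $\Lambda<\infty$. There are $\varepsilon>0$ and $C$ with the following property. Let $(u,\chi)$ be a variational solution in $B_1$ with $|\nabla u|\le\Lambda$ and $|u-s|y||\le\varepsilon$. Let $\ell$ be the area of $\{\chi=0\}\cap B_{1/2}$.*

*(a) There is a harmonic function $h$ with $|\nabla h-(0,s)|\le s/100$ and*
$$\big|u-|h|\big|\le C\ell\log(1/\ell)\quad\text{in }B_{1/2}.$$
*If $\ell=0$, then $u=|h|$ there.*

*(b) If $\ell>0$, then $s<1$, $u$ is classical in $B_{1/2}$, and*
$$\frac1{C\ell}\le\kappa\le\frac C\ell\quad\text{at every point of }F(u)\cap B_{1/2}.$$

*(c) Let $u_k\to s|y|$ be such solutions with $\ell_k>0$, and let $p_k\in F(u_k)\cap B_{1/2}$. Then a subsequence of $u_k(p_k+\ell_kz)/\ell_k$ converges smoothly to a translate of $\rho S_s(z/\rho)$, with $1/C\le\rho\le C$.*

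For a classical solution, $\ell$ is the area of the zero phase in $B_{1/2}$. Small disk solutions and small hairpins show that the conclusion fails for $s=0$ and for $s=1$.

**Corollary 4.** *Suppose that one blow-up of a planar variational solution at $p$ is a wedge of slope $s\ne0,1$. Then near $p$ we have $\chi=1$ and $u=|h|$, with $h$ harmonic and $\nabla h\ne0$. Thus the blow-up is unique, the free boundary is an analytic arc, and holes do not accumulate at $p$.*

The last result is an exact law for the spacing of the holes. Put
$$\mathcal E(s)=(1+s^2)^2\,\mathcal H\Big(\frac{4s^2}{(1+s^2)^2}\Big),\qquad \mathcal H(P)=-P\log P-(1-P)\log(1-P).$$

**Theorem 5.** *Let classical solutions $u_k$ converge locally uniformly to $u$ in a planar domain. Let $\Gamma$ be a connected component of the set of points $p$ at which $u$ blows up to a wedge of slope $s(p)\in(0,1)$. For $q\in F(u_k)$, let $L_k(q)$ be the distance between the centroids of the hole containing $q$ and of the nearest other hole. If $p_k,p_k'\in F(u_k)$ converge to $p,p'\in\Gamma$, then*
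$$\frac{L_k(p_k)}{L_k(p'_k)}\longrightarrow\sqrt{\frac{\mathcal E(s(p'))}{\mathcal E(s(p))}}.$$

**Sources and scope.** Theorem 1 rests on Bi's theorem, which is a preprint, together with Traizet's correspondence and standard consequences of Weiss' monotonicity formula. The additional step is to show that Traizet's surface is always proper, with density two. In [Tr] properness required a "non-thinning" hypothesis.

Theorem 3(a),(b) and Corollary 4 do not use Bi's theorem. Their proof studies the energy in the direction of the crease. This idea comes from Simon [Si], and Bi uses the translation invariance of the corresponding limit measure at infinity. Here we prove a local, quantitative conservation law in conformal coordinates adapted by the Beurling transform.

We do not determine the fine structure of singular points of slope $0$ or $1$, and we do not prove an existence converse to Theorem 5.

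## 2. Variational solutions

Let $Q$ be a smooth positive function. A *$Q$-solution* is a pair $(u,\chi)$ such that:

- $u\ge0$ is Lipschitz and harmonic on $\{u>0\}$;
- $\chi$ is measurable with values in $\{0,1\}$, and $\chi=1$ on $\{u>0\}$;
- in the sense of distributions,
$$Q\nabla\chi=\operatorname{div}\big(2\nabla u\otimes\nabla u-|\nabla u|^2I\big).\tag{2.1}$$

For $Q=1$ these are the variational solutions of [KW]. Classical solutions are locally variational, with $\chi=1_{\{u>0\}}$. If $u$ is classical in $B_R$ and $0\in F(u)$, then $|\nabla u|$ is bounded in $B_{R/2}$ by a universal constant [JK1, §3].

Put $g=u_x-iu_y$ and $\mu=1-\chi$. We also write $\mu(U)=\int_U\mu$. Then (2.1) reads
$$\partial_{\bar z}(g^2)=-Q\,\partial_z\mu.\tag{2.2}$$
Hence composition with a conformal map $\phi$ replaces $Q$ by $|\phi'|^2\,Q\circ\phi$.

The function $u$ is subharmonic, and $\nabla u=0$ a.e. on $\{u=0\}$. Testing $\Delta u=0$ against $(u-\epsilon)^+\varphi$ and letting $\epsilon\to0$ gives
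$$\Delta(u^2)=2|\nabla u|^2.\tag{2.3}$$

The remaining facts in this section are essentially known [W1, W2, KW]. We include the short proofs.

**Lemma 2.1.** *Let $(u_k,\chi_k)$ be $Q_k$-solutions that are locally uniformly bounded and locally uniformly Lipschitz, with $Q_k\to Q>0$ in $C^1_{\rm loc}$. Along a subsequence, $u_k\to u$ locally uniformly and in $H^1_{\rm loc}$, and $\chi_k\to\chi$ in $L^1_{\rm loc}$. The limit is a $Q$-solution.*

*Proof.* For a mollification $u_\epsilon$ of $u$, the right side of (2.1) equals $2\Delta u_\epsilon\nabla u_\epsilon$. So a $Q$-solution with $|\nabla u|\le\Lambda$ satisfies
$$Q|\nabla\chi|\le2\Lambda\,\Delta u\quad\text{as measures}.\tag{2.4}$$
Thus the $\chi_k$ are locally bounded in $BV$. A uniform limit $u$ is harmonic where it is positive, so (2.3) holds for both $u_k$ and $u$. This gives strong convergence of the gradients, and (2.1) passes to the limit. ∎

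For $Q=1$, the Weiss energy
$$W(p,r)=r^{-2}\int_{B_r(p)}(|\nabla u|^2+\chi)-r^{-3}\int_{\partial B_r(p)}u^2$$
is nondecreasing in $r$. It is constant only if $u$ is $1$-homogeneous about $p$ ([W1], [KW, §3]). Hence blow-ups at zeros of $u$ are homogeneous, and so are blow-downs of globally Lipschitz solutions.

A homogeneous solution is a rotation of $c_1y^++c_2y^-$, and (2.1) then says that $u_y^2-\chi$ is constant. So the homogeneous solutions $(u,\chi)$ are, up to rotation,
$$(0,0),\qquad (y^+,1_{\{y>0\}}),\qquad (s|y|,1)\ \text{ with }s\ge0.\tag{2.5}$$
Their Weiss energies are $0$, $\pi/2$ and $\pi$.

**Lemma 2.2.** *Let $(u,\chi)$ be a variational solution in $B_1$ with $|\nabla u|\le\Lambda$.*

*(a) If $0\in\operatorname{supp}\chi$, then $\int_{B_r}\chi\ge c(\Lambda)r^2$ for $r<1$.*

*(b) If $\|u-y^+\|_\infty$ is small enough in terms of $\Lambda$, then in a fixed smaller disk $u$ is classical, $\chi=1_{\{u>0\}}$, and $F(u)$ is a graph with uniform $C^m$ bounds for each $m$.*

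*Proof.* (a) Let $V(r)=\int_{B_r}\chi>0$. For a.e. $r$ we have $\Delta u(B_r)=\int_{\partial B_r}u_r\le\Lambda V'(r)$. By (2.4) and the isoperimetric inequality, $\sqrt{4\pi V}\le(2\Lambda^2+1)V'$. Now integrate.

(b) By Lemma 2.1, $\chi$ is close to $1_{\{y>0\}}$ in $L^1$. By (a), $\operatorname{supp}\chi\cap B_{3/4}\subset\{y>-\eta\}$, with $\eta$ as small as we wish. In particular $(y-2\eta)^+\le u\le(y+2\eta)^+$ in $B_{3/4}$.

Let $q\in\operatorname{supp}\chi\cap B_{1/2}$ be a zero of $u$. Then $W(q,1/4)$ is close to $\pi/2$. By monotonicity, (a) and (2.5), every blow-up at $q$ is a half-plane solution. Hence $q\in F(u)$, and $u$ is a viscosity solution in $B_{1/2}$.

A viscosity solution trapped between $(y\mp2\eta)^+$, with $\eta$ small, has a $C^{1,\alpha}$ graph as its free boundary in a smaller disk [DS, Theorem 1.1]. The hodograph transform gives the higher estimates [KN]. ∎

Consequently, if the limit in Lemma 2.1 (with $Q_k=1$) is a nonconstant classical solution, then the $u_k$ are eventually classical on compact sets and converge smoothly.

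## 3. Entire solutions

**Lemma 3.1.** *A globally Lipschitz variational solution on $\mathbb R^2$ is a constant, a wedge, or a classical solution with $\chi=1_{\{u>0\}}$ and $F(u)\ne\emptyset$.*

*In the last case, either $u$ is of type 1 or 2, or all of the following hold: $\Omega=\{u>0\}$ is connected, $|\nabla u|<1$ in $\Omega$, $\kappa>0$, and every blow-down is a wedge of slope at most $1$ with $\chi=1$.*

*Proof.* If $u$ has no zero, it is constant. Otherwise let $p\in\operatorname{supp}\chi$ be a zero of $u$. By (2.5), $W(p,\infty)\le\pi$. So if $W(p,0+)=\pi$, then $u$ is a wedge. If this happens at no such $p$, then Lemma 2.2 shows that $u$ is classical.

Suppose $u$ is classical and $F(u)\neq\emptyset$. The function $(|\nabla u|^2-1)^+$, extended by zero, is bounded and subharmonic on $\mathbb R^2$. It is therefore constant, and equal to $0$.

For each component $\Omega'$ of $\Omega$, the function $u1_{\Omega'}$ is a classical solution, with $W(p,0+)=\pi/2$ on its free boundary. It is therefore either a half-plane solution, or its blow-downs have $\chi=1$. In the second case $\Omega'=\Omega$, by Lemma 2.2(a) applied to any other component.

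So if $u$ is not of type 1 or 2, then $\Omega$ is connected and $g$ is not constant on it. The maximum principle gives $|g|<1$ in $\Omega$. Hopf's lemma gives $\kappa=-\partial_n|\nabla u|>0$, where $n$ points into $\Omega$. ∎

**Proposition 3.2.** *In the last alternative of Lemma 3.1, $u$ is of type 3, 4 or 5.*

*Proof.* We extend Traizet's map across the zero phase. By (2.2), the form
$$d\Psi=(1-\chi/2)\,dz-\tfrac12\bar g^{\,2}\,d\bar z\tag{3.1}$$
is closed on $\mathbb C$, so it defines a Lipschitz map $\Psi$. In the zero phase $D\Psi=I$. In $\Omega$, $D\Psi$ is symmetric, with eigenvalue $(1-|g|^2)/2$ along $\nabla u$ and eigenvalue $(1+|g|^2)/2$ in the perpendicular direction.

Thus $\Psi$ is the gradient of a convex function whose Hessian is positive definite off $F(u)$. Since $F(u)$ contains no segment, this function is strictly convex. Hence $\Psi$ is injective.

On $\overline\Omega$, the map $X=(\Psi,u)$ into $\mathbb R^3$ is harmonic and conformal, with conformal factor $(1+|g|^2)/2$. Its image meets $\{x_3=0\}$ orthogonally along $X(F(u))$. Reflection in that plane gives a connected, injectively immersed minimal surface $M$ without boundary.

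Every sequence $R\to\infty$ has a subsequence along which, after a rotation, $u_R=u(R\,\cdot)/R\to s|y|$ and $\chi_R=\chi(R\,\cdot)\to1$ in the sense of Lemma 2.1. By (3.1),
$$X_R:=X(R\,\cdot)/R\longrightarrow\Big(\tfrac{1+s^2}2x,\ \tfrac{1-s^2}2y,\ s|y|\Big)$$
locally uniformly. The limit has norm $\lambda|z|$, where $\lambda=(1+s^2)/2\ge1/2$. It follows that $|X(z)|\ge|z|/3$ for large $|z|$, so $M$ is properly embedded. Moreover,
$$\frac{\operatorname{Area}(M\cap B_R)}{R^2}=2\int_{\{|X_R|<1\}}\chi_R\Big(\frac{1+|\nabla u_R|^2}{2}\Big)^2\longrightarrow2\lambda^2\cdot\frac{\pi}{\lambda^2}=2\pi .$$
By Bi's theorem, $M$ is a catenoid or a Scherk surface.

The plane $\{x_3=0\}$ is a plane of symmetry of $M$, and vertical lines meet $M$ at most twice. So a catenoid has vertical or horizontal axis, and a Scherk surface has its axis in $\{x_3=0\}$. In the Scherk case, after a horizontal rigid motion and a dilation, $M$ has the standard equation
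$$\cos^2\!\alpha\,\cosh\frac{x_2}{\lambda\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{x_3}{\lambda\sin\alpha}=\cos\frac{x_1}\lambda,\tag{3.2}$$
where $0<\alpha<\pi/2$, $s=\tan(\alpha/2)$ and $\lambda=(1+s^2)/2$.

These three kinds of surfaces are the ones associated with the solutions of types 3, 4 and 5 [Tr, §7]. Finally, $M$ determines $u$ up to translation, because $dz=2\partial\Psi$ and $u=x_3$ on $M\cap\{x_3>0\}$. ∎

**Proof of Theorem 1.** Lemma 3.1 and Proposition 3.2 classify the entire solutions. The Lipschitz bound and Lemmas 2.1–2.2 give the convergence. A constant limit vanishes, so it is the wedge of slope $0$.

Suppose $u_k\to s|y|$ with $s>1$. Choose $1<s'<s$ and put $P=s'y+2y^2-x^2$. Then $s|y|-P$ has a strict local minimum at $0$, so $u_k-P$ has local minima at points $z_k\to0$. Off $F(u_k)$ we have $\Delta(u_k-P)=-2$, so $z_k\in F(u_k)$. The free boundary condition then forces $|\nabla P(z_k)|\le1$, a contradiction.

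The wedges of slope $0$, $s\in(0,1)$ and $1$ occur as blow-downs of types 3, 5 and 2 respectively. ∎

**Proof of Corollary 2.** Suppose $(u_k,p_k)$ is a counterexample with $K=k$. Start from $q=p_k$. Whenever some free boundary point within distance $k/(8|\kappa(q)|)$ of $q$ has curvature larger than $2|\kappa(q)|$ in absolute value, replace $q$ by that point. The process stops at a point $q_k$ with $|q_k-p_k|\le k/(4|\kappa(p_k)|)$.

Rescale about $q_k$ so that $|\kappa(0)|=1$. Then $|\kappa|\le2$ in $B_{k/8}$. Pass to a limit $U$ by Theorem 1.

The free boundary arc $\gamma_k$ through $0$ divides $B_{1/10}$ in two. Keep the solution on the positive side of $\gamma_k$ and replace it by zero on the other side. This gives classical solutions in $B_{1/10}$. Their limit has $0\in\operatorname{supp}\chi$, by Lemma 2.2(a), and has $\chi=0$ on a disk with $0$ on its boundary. Its blow-up at $0$ is therefore a half-plane solution.

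By Lemma 2.2(b), the arcs $\gamma_k$ converge smoothly near $0$ to a curve in $F(U)$ with nonzero curvature. So $U$ is of type 3, 4 or 5, the convergence is smooth, and $\kappa(q_k)>0$. This is a contradiction. ∎

## 4. Two estimates near a wedge

For a $Q$-solution $(v,\chi)$ define
$$G=(v_x-iv_y)^2+1,\qquad E(U)=\int_U|G|^{6/5}.$$
Note that $G=0$ for $v=|y|$. Of the two factors $v_x-iv_y\pm i$ of $G$, both have modulus at least $|v_x|$ and one has modulus at least $1$. Also $G=1$ a.e. on $\{\chi=0\}$. Hence
$$|v_x|\le|G|,\qquad \big||\nabla v|^2-1\big|\le|G|,\qquad \mu(U)\le E(U).\tag{4.1}$$

The first estimate is a conservation law for $v_x^2$ whose error is superlinear in $E$.

**Lemma 4.1.** *There is an absolute constant $n$ with the following property. Let $D$ be open and convex, with $B_{1/2}\subset D\subset B_4$. Let $0<\delta\le1/4$ and $D_\delta=\{z\in D:\operatorname{dist}(z,\partial D)>\delta\}$. Let $(v,\chi)$ be a $Q$-solution in $D$ with $\|v\|_{C^{0,1}}+\|Q\|_{C^1}\le\Lambda$ and $E(D)\le\tau\le1$. Write $\lesssim$ for $\le C(\Lambda)\delta^{-n}$. Then there is $y_0\in\mathbb R$ such that:*

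*(i) $|v^2-(y-y_0)^2|\lesssim\tau^{5/6}$ in $D_\delta$;*

*(ii) $\int_{D_\delta\cap\{|y-y_0|\ge\delta\}}v_x^2\lesssim\tau^{5/3}$;*

*(iii) for every $\varphi\in C_c^\infty(D_\delta)$ with $\varphi_y=0$ on $\{|y-y_0|<\delta\}$,*
$$\Big|\int4v_x^2\,\varphi_x+\mu\, Q_x\,\varphi\Big|\lesssim\tau^{10/9}\|\varphi\|_{C^2}.$$

*Proof.* Put $\theta=\tau^{5/6}$, so that $\|G\|_{L^{6/5}}\le\theta$. The exponent $n$ increases finitely many times during the proof. We may assume that $\theta$ is at most a small multiple of a fixed high power of $\delta$, since otherwise the claims are trivial after increasing $n$.

Let $N$ be the Newtonian potential of $2(|\nabla v|^2-1)1_D$. By (4.1) and the Calderón–Zygmund and Sobolev inequalities,
$$\|N\|_{L^\infty(D)}+\|\nabla N\|_{L^2(D)}\le C\theta.$$
By (2.3), $H=v^2-y^2-N$ is harmonic, and it is bounded. Its derivative $H_x=2vv_x-N_x$ has $L^{6/5}$ norm at most $C\theta$. Interior estimates and $H_{yy}=-H_{xx}$ give $|H_x|+|D^2H|\lesssim\theta$ on the convex set $D_\delta$. Hence, for some constants $y_0,c_0$ with $|y_0|\le C$,
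$$v^2=(y-y_0)^2+c_0+e_0,\qquad \|e_0\|_{L^\infty(D_\delta)}+\|\nabla e_0\|_{L^2(D_\delta)}\lesssim\theta .$$
Insert this into the identity $|\nabla v^2|^2-4v^2=4v^2(|\nabla v|^2-1)$ and integrate over $B_{1/4}$. This gives $|c_0|\lesssim\theta$. After translating so that $y_0=0$, we have
$$v^2=y^2+e,\qquad \|e\|_{L^\infty(D_\delta)}+\|\nabla e\|_{L^2(D_\delta)}\lesssim\theta.\tag{4.2}$$
This proves (i). Since $e_x=2vv_x$, it also proves (ii).

For (iii), put $a=v_y^2-v_x^2-1$ and $b=2v_xv_y$. Equation (2.1) becomes
$$-Q\mu_x=-a_x+b_y,\qquad -Q\mu_y=b_x+a_y .$$
Test the first equation against $\varphi$, test the second against $y\varphi_x$, and subtract:
$$\int\mu Q_x\varphi-\int\mu\, y\,(Q\varphi_x)_y=2\int a\varphi_x+\int\big(-b\varphi_y+yb\,\varphi_{xx}+ya\,\varphi_{xy}\big).\tag{4.3}$$
On $\{\mu=1\}$ we have $|y|\lesssim\theta^{1/2}$. So the second term on the left is $\lesssim\tau\theta^{1/2}\|\varphi\|_{C^2}\le\theta^{4/3}\|\varphi\|_{C^2}$.

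We now linearize the last integral. Where $v>0$,
$$a=\frac{4ye_y-4e+e_y^2-e_x^2}{4v^2},\qquad yb-e_x=\frac{e_x(ye_y-2e)}{2v^2}.$$
By (4.2), on $D_\delta\cap\{|y|\ge\delta\}$ both $a-(e/y)_y$ and $b-e_x/y$ have $L^1$ norm $\lesssim\theta^2$. This set contains the supports of $\varphi_y$ and $\varphi_{xy}$.

The term with $\varphi_{xx}$ needs an estimate up to the axis. On $\{|y|\ge\theta^{1/3}\}$ we have $v^2\ge\theta^{2/3}/2$, so $yb-e_x$ has $L^1$ norm $\lesssim\theta^{4/3}$ there. On $\{|y|<\theta^{1/3}\}$,
$$|yb-e_x|=2|v_x|\,|yv_y-v|\le C\theta^{1/3}|G|,$$
which gives the same bound.

So, up to an error $\lesssim\theta^{4/3}\|\varphi\|_{C^2}$, the last integral in (4.3) equals
$$\int\Big(-\frac{e_x}y\varphi_y+e_x\varphi_{xx}+y\Big(\frac ey\Big)_y\varphi_{xy}\Big)=-\int e\,\Delta\varphi_x=-\int(2a+4v_x^2)\varphi_x .$$
The first equality is integration by parts, and the second is (2.3). The terms in $a$ now cancel in (4.3). Since $\theta^{4/3}=\tau^{10/9}$, this proves (iii). ∎

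The second estimate says that holes force $v_x^2$ to be large. This is where $s\neq1$ is used.

**Lemma 4.2.** *Let $Q_0>0$, $Q_0\ne1$, $\Lambda<\infty$ and $\eta>0$. There are $\varepsilon_1>0$ and $C_\eta$ with the following property. If $(v,\chi)$ is a $Q$-solution in $B_2$ with $|\nabla v|\le\Lambda$, $\|Q-Q_0\|_{C^1}\le\varepsilon_1$ and $\mu(B_2)\le\varepsilon_1$, then*
$$\mu(B_1)\le C_\eta\int_{B_2}v_x^2+\eta\,E(B_2).$$

*Proof.* Put $c_0=\min(1,|Q_0-1|)^{6/5}$ and $\beta=\min(1/2,\,c_0\eta/50)$. Let $p\in B_1$ be a density point of $\{\chi=0\}$, so that $v(p)=0$. Let $r$ be the largest radius in $(0,1]$ with $\mu(B_r(p))=\beta|B_r|$, and put $B=B_r(p)$. For small $\varepsilon_1$ this radius exists, $r\le1/5$, and $\mu(B_{5r}(p))\le25\beta|B|$.

We claim that if $\varepsilon_1$ and $\gamma>0$ are small enough, then
$$\int_Bv_x^2\ge\gamma|B|\qquad\text{or}\qquad E(B)\ge c_0|B|/2 .$$
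Otherwise, rescaling and Lemma 2.1 give a $Q_0$-solution in $B_1$ with $v_x=0$, $\mu(B_1)=\beta\pi$ and $E(B_1)\le c_0\pi/2$. By (2.1), $v_y^2-Q_0\chi$ is constant. It vanishes a.e. on $\{\chi=0\}$, so it is zero. Then $G=1-Q_0\chi$ and $E(B_1)\ge c_0\pi$, a contradiction.

By Vitali's lemma, choose disjoint disks of this kind whose fivefold enlargements cover almost all of $\{\chi=0\}\cap B_1$. Summing over them gives
$$\mu(B_1)\le25\beta\Big(\gamma^{-1}\int_{B_2}v_x^2+2c_0^{-1}E(B_2)\Big).\qquad∎$$

## 5. Proof of Theorem 3

In this section $c$ and $C$ depend only on $s$ and $\Lambda$. We write $o(1)$ for quantities that tend to $0$ with $\varepsilon$, uniformly in $u$. By Lemma 2.1, $\mu(B_1)=o(1)$ and $\|g^2+s^2\|_{L^2(B_1)}=o(1)$.

### Step 1. Adapted coordinates

Fix $N=9(n+2)$, with $n$ from Lemma 4.1. Put
$$R_j=0.8+0.2\cdot2^{-j},\qquad \delta_j=R_j-R_{j+1},\qquad \nu_j=\mu(B_{R_j}).$$

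Suppose first that $\nu_{j+1}\le2^{-N}\nu_j$ for all $j\ge0$. Then $\mu=0$ in $B_{0.8}$, so $\ell=0$ and $g^2$ is holomorphic there. In $B_{0.7}$, use the conformal coordinate $f=z+o(1)$ with $s^2f'^2=-g^2$. In this coordinate $v=u/s$ has $G=0$. So $v$ is a convex function of $y$ with $|v_y|=1$, affine where positive, and close to $|y|$. Hence $v=|y-y_0|$, and the theorem holds in this case.

Otherwise let $j$ be the first index with $\nu_{j+1}>2^{-N}\nu_j$. Put $\nu=\nu_j>0$ and $\delta=\delta_j$. Then
$$\nu_i\le2^{-Ni}\nu_0\quad(i\le j),\qquad\text{so}\qquad \delta^{-n-2}\nu^{1/9}=o(1).\tag{5.1}$$

Let $\mathcal B$ be the Beurling transform. It has kernel $-1/(\pi z^2)$, is bounded on $L^q$ for $1<q<\infty$, and satisfies $\partial_{\bar z}\mathcal B=\partial_z$. By (2.2),
$$\Phi=g^2+\mathcal B(\mu1_{B_{R_j}})$$
is holomorphic in $B_{R_j}$. Likewise $\Phi_0=g^2+\mathcal B(\mu1_{B_1})$ is holomorphic in $B_1$, and $\Phi_0=-s^2+o(1)$ in $L^2(B_1)$.

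Let $B^*=B_{R_j-\delta/2}\subset B_{0.95}$. For $i<j$, the annulus $B_{R_i}\setminus B_{R_{i+1}}$ lies at distance at least $\delta_i/4$ from $B^*$. Hence
$$\|\Phi-\Phi_0\|_{C^1(B^*)}\le C\sum_{i<j}\nu_i\delta_i^{-3}=o(1),$$
and so $\Phi=-s^2+o(1)$ in $C^1(B^*)$.

Choose $f$ holomorphic on $B^*$ with $s^2f'^2=-\Phi$, $f(0)=0$, and $f=z+o(1)$ in $C^2$. Then $D=f(B^*)$ is convex and contains $B_{0.79}$. On $D$, the function $v=s^{-1}u\circ f^{-1}$, with phase $\chi\circ f^{-1}$, is a $Q$-solution, where
$$Q=|\Phi|^{-1}\circ f^{-1}=s^{-2}+o(1)\ \text{ in }C^1,\qquad G=\frac{\mathcal B(\mu1_{B_{R_j}})}{\Phi}\circ f^{-1}.\tag{5.2}$$

In Steps 2–4 we work in these coordinates, and $x,y,\mu$ refer to $v$. The $L^{6/5}$ bound for $\mathcal B$ gives $E(D)\le C\nu$. For $p\in B_{0.6}$ and $r\le0.08$, split the argument of $\mathcal B$ into the part in $f^{-1}(B_{2r}(p))$ and the rest. Using the $L^{6/5}$ bound on the first part and the kernel bound on the second, we get
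$$E(B_r(p))\le C\mu(B_{2r}(p))+Cr^2\Big(\nu+\int_{D\setminus B_{2r}(p)}\frac{\mu(w)}{|w-p|^2}\Big)^{6/5}.\tag{5.3}$$

### Step 2. The energy is spread along the whole crease

Fix a smooth $\zeta$ supported in $(-2,2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Put $\omega=\zeta/\int\zeta$ and $r_0=1/50$. For a zero $p=(x_p,y_p)\in B_{0.6}$ of $v$ and $r\le r_0$, define
$$T(p,r)=\int\frac1r\,\omega\Big(\frac{x-x_p}r\Big)\,\zeta\Big(\frac{y-y_p}r\Big)\,v_x^2 .$$
We claim that
$$c\nu\le T(p,r_0)\le C\nu.\tag{5.4}$$
The upper bound follows from $v_x^2\le C|G|^{6/5}$.

For the lower bound put $d=\delta/100$. The set $f(B_{R_{j+1}})$ lies in $D_{40d}$, and by the choice of $j$ its $\mu$-measure is at least $c\nu$. Cover it by disks of radius $d$ whose doubles have bounded overlap. Since $\nu/d^2=o(1)$, Lemma 4.2 applies to each disk after rescaling. Summing, with a fixed small $\eta$, we obtain
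$$\int_{D_{30d}}v_x^2\ge c\nu .$$

Apply Lemma 4.1 in $D$, with $d$ in place of $\delta$ and $\tau=C\nu$. By (i) and (5.1), $y_0=o(1)$. By (ii), the part of $D_d$ where $|y-y_0|\ge d$ contributes $o(1)\nu$ to $\int v_x^2$.

Let $I=\{x:(x,y_0)\in D_{10d}\}$. Choose $\psi_1\in C_c^\infty(I)$ with $0\le\psi_1\le1$, $|\psi_1'|\le C/d$, and $\psi_1(x)=1$ whenever $(x,y_0)\in D_{20d}$. Define $\psi\in C_c^\infty(I)$ by
$$\psi'=\psi_1-\Big(\int\psi_1\Big)\frac1{r_0}\,\omega\Big(\frac{x-x_p}{r_0}\Big).$$
Use (iii) with $\varphi=\psi(x)\zeta((y-y_0)/d)$, which satisfies $|\varphi|\le C$ and $\|\varphi\|_{C^2}\le Cd^{-2}$. Since $\nabla Q=o(1)$ and $y_p=o(1)$, (5.1) gives
$$\Big(\int\psi_1\Big)T(p,r_0)=\int\psi_1(x)\,\zeta\Big(\frac{y-y_0}d\Big)v_x^2+o(1)\nu\ \ge\ c\nu .$$
This proves (5.4).

### Step 3. Descent to the scale $\nu$

Fix a zero $p\in B_{0.6}$. All disks in this step are centred at $p$. Call the radii $2^{-i}r_0$, $i\geq 0$, dyadic. We show that for suitable constants $M$ and $A$,
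$$E(B_{4r})\le M\nu r\qquad\text{for all dyadic }r\ge A\nu.\tag{5.5}$$
The constants will be chosen in the order $\eta,M,A,\varepsilon$. Until they are fixed, $c$ and $C$ do not depend on them.

Suppose that (5.5) holds at a radius $r\ge A\nu$. Apply Lemma 4.1 to $v(p+rz)/r$ on $B_4$, with $\delta=1/4$ and $\tau=M\nu/r\le M/A$. If $M/A$ is small, then (i) and $v(p)=0$ give $|y_0|\le1/4$ and
$$\big|v-|y-y_p|\big|\le r/20\quad\text{in }B_r.\tag{5.6}$$
Use (iii) with $\varphi=\psi(x)\zeta(y)$, where $\psi$ has compact support and $\psi'=\omega(x)-2\omega(2x)$. Use (ii) to replace $\zeta(y)$ by $\zeta(2y)$ in the second term. After scaling back,
$$|T(p,r)-T(p,r/2)|\le C\nu\Big(M^{10/9}(\nu/r)^{1/9}+M\|\nabla Q\|_\infty\,r\Big).\tag{5.7}$$

We prove (5.5) by downward induction. If $M$ is large, it holds for $r\ge r_0/64$, because $E(D)\le C\nu$. Let $A\nu\le r<r_0/64$, and assume (5.5) at all larger dyadic radii. The errors (5.7) at these radii sum to at most $C\nu(M^{10/9}A^{-1/9}+o(1)M)$. So for large $A$ and small $\varepsilon$, (5.4) gives
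$$c\nu\le T(p,r')\le C\nu\qquad\text{for all dyadic }r'\ge r.\tag{5.8}$$
Since $\mu(B_{16r})/r^2\le4M/A$ is small, Lemma 4.2 gives
$$\mu(B_{8r})\le C_\eta\int_{B_{16r}}v_x^2+\eta E(B_{16r})\le(CC_\eta+4\eta M)\,\nu r .$$
By the induction hypothesis, the bracket in (5.3) at radius $4r$ is at most $CM\nu/r$. Therefore
$$E(B_{4r})\le C\mu(B_{8r})+CM^{6/5}A^{-1/5}\nu r\le C\big(C_\eta+\eta M+M^{6/5}A^{-1/5}\big)\nu r.\tag{5.9}$$
The right side is at most $M\nu r$ if we take $\eta$ small, then $M$ large, then $A$ large. This proves (5.5).

We also have $c\nu r\le rT(p,r)\le CE(B_{4r})$. For large $A$, the first inequality in (5.9) then gives $\mu(B_{8r})\ge c\nu r$. With all constants now fixed,
$$c\nu r\le\mu(B_r(p))\le E(B_r(p))\le C\nu r\qquad(C\nu\le r\le r_0).\tag{5.10}$$
The function $v$ has a zero near the origin, since $|y|$ is not harmonic. Hence $c\nu\le\ell\le\nu$.

### Step 4. Proof of (a)

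For $w\in B_{0.55}$, let $d(w)$ be the distance from $w$ to $\{v=0\}$. The kernel bound in (5.2) and the upper bound in (5.10) give $|G|\le C\nu/d$. Where $d\ge C\nu$ we therefore have $|\nabla v|\ge1/2$, and the gradient estimate for positive harmonic functions gives $v\ge d/4$. Also $v\le Cd$. Thus, on $\{v>0\}\cap B_{0.55}$,
$$d\le C(v+\nu),\qquad |v_x|+\big||v_y|-1\big|\le C\nu/v.\tag{5.11}$$

Consider a vertical chord of $B_{0.55}$ with $|x|\le0.51$. For a large constant $C_1$, (5.11) shows that $v_y\ne0$ where $v>C_1\nu$. So the subset $J(x)$ of the chord where $v\le C_1\nu$ is an interval. It is nonempty, because $v=|y|+o(1)$ has an interior minimum on the chord. By (5.11), $J(x)$ lies within $C\nu$ of a zero of $v$. By (5.6), its length is at most $C\nu$.

Pick $y(x)\in J(x)$. Integrating $|dy|=(1+O(\nu/v))\,|dv|$ on each side of $J(x)$ gives
$$v(x,y)=|y-y(x)|+O(\nu\log(1/\nu)).$$
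On the line $y=1/10$ we have $|v_x|\le C\nu$. Hence $y(x)=y(0)+O(\nu\log(1/\nu))$. This proves (a), with $h=s(\operatorname{Im}f-y(0))$.

### Step 5. Proof of (b) and (c)

Take any sequence of solutions to which Steps 1–4 apply, with $0<\nu_k\to0$. Let $p_k\in B_{1/2}$ be zeros of $u_k$. Along a subsequence, $u_k(p_k+\nu_kz)/\nu_k$ converges to a globally Lipschitz entire variational solution $U$, and $|\Phi_k(p_k)|^{1/2}\to\sigma$. For small $\varepsilon$, the number $\sigma$ is positive and lies strictly on the same side of $1$ as $s$.

By the upper bound in (5.10), $G$ vanishes for every blow-down of $U$, read in the adapted coordinates. So every blow-down of $U$ is a wedge of slope $\sigma$, whose crease is horizontal in those coordinates. By the lower bound in (5.10), the phase $\chi$ of $U$ is not identically $1$.

Thus $U$ is not a constant or a wedge. Since $\sigma\ne1$, it is not of type 1 or 2. By Lemma 3.1, $U$ is classical with $\kappa>0$, and $\sigma<1$. By Lemma 2.2, the rescaled solutions are eventually classical on compact sets and converge smoothly.

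If (b) failed, we could choose such a sequence with $\varepsilon_k\to0$ that violates it at $p_k$ with $C=k$. This contradicts the previous paragraph, since $\ell_k$ and $\nu_k$ are comparable. So (b) holds.

The disk solution blows down to $0$, and the hairpin to a wedge of slope $1$. Proposition 3.2 therefore shows that
$$U\text{ is a rigid motion of }\rho S_\sigma(z/\rho),\tag{5.12}$$
and (5.10) gives $c\le\rho\le C$. If $u_k\to s|y|$, then $\sigma=s$ and $f_k\to z$. This proves (c). ∎

**Proof of Corollary 4.** Apply Theorem 3 at a small scale about $p$. If $\ell>0$, then $u$ is classical near $p$ and cannot blow up to a wedge of positive slope. So $\ell=0$, and $u=|h|$. ∎

## 6. The spacing law

For $u=S_s$, let $\langle\cdot\rangle$ denote the average in $x$ over a period. Put
$$a(s)=\int_{\mathbb R}\langle\mu\rangle\,dy,\qquad t(s)=\int_{\mathbb R}\langle u_x^2\rangle\,dy .$$

**Lemma 6.1.** *We have $t=\mathcal E/4$ and $s\,\dfrac{dt}{ds}=2t-a$.*

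*Proof.* Let $s=\tan(\alpha/2)$, so that $\sin\alpha=2s/(1+s^2)$ and $\cos\alpha=(1-s^2)/(1+s^2)$. The map $\Psi$ is a translation on each hole, so setting $x_3=0$ in (3.2) gives (1.1).

The area of $\{|X|<\pi/2,\ k\cosh Y\le\cos X\}$ vanishes at $k=1$. Its derivative in $k$ is
$$-\frac2k\int_{\cos X>k}\frac{\cos X\,dX}{\sqrt{\cos^2X-k^2}}=-\frac{2\pi}k .$$
Taking $k=\cos\alpha$, we get $a=(1-s^4)\log\sec\alpha$.

The function $u$ is even in $y$, and it is periodic and harmonic for large $|y|$. So $u=s|y|+b+O(e^{-|y|})$ for a constant $b$, with the corresponding estimate for $\nabla u$. Averaging the second component of (2.1) gives
$$\langle u_y^2-u_x^2+\mu\rangle=s^2.\tag{6.1}$$
By (3.1) and (6.1), $\partial_y\langle\operatorname{Im}\Psi\rangle=(1-s^2)/2+\langle\mu\rangle$. By symmetry, as $y\to+\infty$,
$$x_2=\operatorname{Im}\Psi=\tfrac12(1-s^2)y+\tfrac12a+o(1).$$
Equation (3.2) gives $u=x_3=x_2\tan\alpha+2s\log\cot\alpha+o(1)$. Therefore
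$$b=s(1+s^2)\log\sec\alpha+2s\log\cot\alpha .$$

By (2.3), $\int_{-Y}^Y\langle|\nabla u|^2\rangle\,dy=2s(sY+b)+o(1)$ as $Y\to\infty$. Subtracting the integral of (6.1) gives $2t=2sb+a$. That is,
$$t=\tfrac12(1+s^2)^2\big(\log\sec\alpha+\sin^2\!\alpha\,\log\cot\alpha\big)=\tfrac14(1+s^2)^2\,\mathcal H(\sin^2\alpha).$$
Now differentiate, using $\mathcal H'(\sin^2\alpha)=2\log\cot\alpha$ and $\frac d{ds}\sin^2\alpha=8s(1-s^2)/(1+s^2)^3$. The result is $dt/ds=2b$. Hence $s\,dt/ds=2t-a$. ∎

**Proof of Theorem 5.** Every point of $\Gamma$ is a limit of points of $F(u_k)$, because $u$ is not harmonic near it. So the $u_k$ are uniformly Lipschitz near each point of $\Gamma$, and Corollary 4 applies to $u$.

The assertion is transitive in the sequences $(p_k)$, and $\Gamma$ is connected. It therefore suffices to prove it near a given point of $\Gamma$. We may also pass to subsequences freely. After a rigid motion and a dilation, we may assume that the $u_k$ satisfy the hypotheses of Theorem 3 with some $s\in(0,1)$, that $p,p'\in B_{1/4}$, and that $0<\nu_k\to0$.

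By Step 1 of §5, $\Phi_k\to(u_x-iu_y)^2$. So $f_k\to f$ and $Q_k\to Q$ smoothly on $B_{3/4}$. By Lemma 4.1(i), $v_k\to|y-y_0|$ for some $y_0$. Let $\sigma(x)$ be the slope of $u$ at $f^{-1}(x+iy_0)$. Then $Q(x,y_0)=\sigma(x)^{-2}$.

*The limit equation.* On $(-0.4,0.4)$ consider the functions
$$t_k(x)=\nu_k^{-1}\int_{|y|<0.1}(v_k)_x^2\,dy,\qquad m_k(x)=\nu_k^{-1}\int_{|y|<0.1}\mu_k\,dy .$$
The $t_k$ are bounded in $L^1$. The $m_k$ are bounded in $L^\infty$, because $|J(x)|\le C\nu_k$. Let $\bar t$ and $\bar m$ be their weak limits. Apply Lemma 4.1 on $B_{3/4}$ with a fixed small $\delta$, divide by $\nu_k$, and let $k\to\infty$. This gives
$$4\,\bar t\,'=\bar m\,(\sigma^{-2})',\tag{6.2}$$
where the prime denotes $d/dx$. In particular, $\bar t$ is a Lipschitz function.

*Identification of $\bar t$.* Let $q_k\to(x,y_0)$ be zeros of $v_k$, and let $V$ be a limit of $v_k(q_k+\nu_kz)/\nu_k$. By (5.12), $V$ comes from $\rho S_\sigma(\cdot/\rho)$ for some $\rho$, where $\sigma=\sigma(x)$. It is obtained by multiplying lengths by $|f'|=\sigma/s$ and dividing values by $s$, and its axis is horizontal.

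Summing (5.7) gives
$$\nu_k^{-1}\big|T(q_k,r)-T(q_k,r')\big|\le C\big((\nu_k/r')^{1/9}+r\big)$$
for dyadic radii $A\nu_k\le r'\le r$. Take $r'$ between $R\nu_k$ and $2R\nu_k$. Let $k\to\infty$, and then let $R\to\infty$ and $r\to0$. We obtain
$$\bar t(x)=\int_{\mathbb R}\langle V_x^2\rangle\,dy=\frac{\rho\,t(\sigma)}{s\,\sigma}.\tag{6.3}$$
So $\rho=\rho(x)$ does not depend on the choice of $q_k$ or $V$, and it is a Lipschitz function of $x$.

*Identification of $\bar m$.* Fix $x$. By Step 4 of §5 there are zeros $q_k$ within $C\nu_k$ of the vertical line through $x$. Fix a large $R$. By (5.6), all zeros lying over $(x-R\nu_k,x+R\nu_k)$ are within $CR\nu_k$ of $q_k$.

Hence every limit point of the averages of $m_k$ over these intervals is within $C/R$ of the hole area of $V$ per unit length. Averaging over shrinking intervals does not change the weak limit. Therefore
$$\bar m(x)=\frac{\rho\,\sigma\,a(\sigma)}{s}\quad\text{a.e.}\tag{6.4}$$

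*Conclusion.* Insert (6.3) and (6.4) into (6.2), writing $t=t(\sigma(x))$ and $a=a(\sigma(x))$. This gives $4(\rho t/\sigma)'=-2\rho a\sigma'/\sigma^2$. By Lemma 6.1,
$$(\rho t)'=\rho\,\frac{2t-a}{2\sigma}\,\sigma'=\frac12\rho\,t'.$$
Hence $\rho^2t=\rho^2\mathcal E(\sigma)/4$ is constant.

By the smooth convergence in (5.12), $L_k(p_k)/\nu_k$ tends to $2\pi\rho$, evaluated at the point corresponding to $p$. The same holds for $p'_k$ and $p'$. The theorem follows. ∎
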